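# Near-Exact Distance Oracles for Any Number of Failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** A distance sensitivity oracle preprocesses a graph $G$ and, given two vertices and a set $F$ of $f$ failures, estimates their distance in $G-F$. All previous oracles with stretch $1+\varepsilon$ either pay a factor exponential in $f$, in space or in query time, or need at least linear time per query.

We remove the exponential dependence for undirected graphs with polynomial weights. Our oracle has stretch $1+\varepsilon$, space $n^{2+o(1)}$ and preprocessing time $n^{\omega+o(1)}$. It handles any number $f$ of vertex and edge failures in query time $f^2n^{o(1)}$. Up to the factors $n^{o(1)}$, the space is optimal, the query time is optimal under the Online Matrix-Vector conjecture, and the preprocessing time is that of Boolean matrix multiplication.

We also show that the Thorup–Zwick trade-off survives multiple failures. For all constants $k$ and $\varepsilon$, we obtain stretch $2k-1+\varepsilon$ with space $f^{O(1)}n^{1+1/k+\varepsilon}$ and query time $f^{O(1)}n^{\varepsilon}$. Finally, we give an $ST$-diameter oracle with stretch $3+\varepsilon$ for any number of edge failures, and show that the constant $3$ is optimal under the Orthogonal Vectors conjecture.

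**Keywords:** distance sensitivity oracles, diameter oracles, vertex failures, hopsets, fault-tolerant data structures

## 1 Introduction

When some nodes and links of a large network go down, one would like to learn the new distances at a cost that depends on the size of the outage and not on the size of the network. An *$f$-fault-tolerant distance sensitivity oracle* ($f$-DSO) formalizes this task. It preprocesses an $n$-vertex graph $G=(V,E)$. A query consists of vertices $s,t$ and a set $F\subseteq V\cup E$ of at most $f$ failures. The oracle has *stretch* $\sigma$ if its answer lies between $d_{G-F}(s,t)$ and $\sigma\cdot d_{G-F}(s,t)$.

These oracles are also the building blocks of other fault-tolerant data structures. Bilò, Choudhary, Cohen, Friedrich, Krogmann, and Schirneck [6] turn an $f$-DSO with stretch $\sigma$ into oracles for the diameter (stretch $1+\sigma$) and the $ST$-diameter (stretch $1+3\sigma$) under edge failures. Their results inherit the limits of the available DSOs, which are severe once $f$ grows.

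Table 1 shows the situation. The exact and $(1+\varepsilon)$-approximate oracles are exponential in $f$ or take time $\Omega(n)$ per query. The oracles that avoid both problems have a stretch that grows with $f$ or is a large constant. For subquadratic space, even two failures are not understood. Without failures, Thorup and Zwick [32] achieve stretch $2k-1$ in space $O(kn^{1+1/k})$ with query time $O(k)$. No oracle for $f\ge2$ comes close to all three bounds.

> **Question.** Can a distance oracle tolerate $f$ failures with essentially the stretch, space, and query time of the failure-free setting, at an overhead that is only polynomial in $f$?

We give an affirmative answer for undirected graphs. Throughout, edge weights are positive integers bounded by a polynomial in $n$, and $\omega$ is the matrix multiplication exponent.

**Table 1.** Oracles for multiple failures. Here $\varepsilon>0$, $0<\alpha<1/2$ and the integer $k\ge1$ are constants. Rows marked † are for unweighted graphs. The row for [3] also assumes constant $f$ and unique shortest paths.

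| Failures | Stretch | Space | Query time | Ref. |
|---|---|---|---|---|
| edges | $1$ | $O(fn^4)$ | $f^{O(f)}$ | [18] |
| both † | $1$ | $O(n^2)$ | $\widetilde O(f^{\omega-1}n)$ | [28] |
| edges | $1+\varepsilon$ | $n^2(\log n)^{O(f)}$ | $\widetilde O(f^5)$ | [10] |
| vertices | $1+\varepsilon$ | $n^{2+1/k}(\log n)^{O(f)}$ | $\widetilde O(f^{2k+6})$ | [16] |
| **both** | $1+\varepsilon$ | $n^{2+o(1)}$ | $f^2n^{o(1)}$ | **Theorem 1** |
| edges † | $3+\varepsilon$ | $\widetilde O(n^{2-\alpha/(f+1)})$ | $O(n^\alpha)$ | [3] |
| edges | $(8k-2)(f+1)$ | $\widetilde O(fn^{1+1/k})$ | $\widetilde O(f)$ | [11] |
| edges | $O(k^4)$ | $\widetilde O(f^4n^{1+1/k})$ | $\widetilde O(f^5n^{1/k})$ | [22] |
| vertices | $O(k^6)$ | $\widetilde O(f^2n^{1+1/k})$ | $\widetilde O(f^5n^{1/k})$ | [29] |
| **both** | $2k-1+\varepsilon$ | $f^{O(1)}n^{1+1/k+\varepsilon}$ | $f^{O(1)}n^\varepsilon$ | **Theorem 2** |

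**Theorem 1.** *Let $G$ be an undirected weighted graph, and let $0<\varepsilon\le1$ satisfy $1/\varepsilon=n^{o(1)}$. There is a randomized DSO for $G$ with stretch $1+\varepsilon$, space $n^{2+o(1)}$, and expected preprocessing time $n^{\omega+o(1)}$. The preprocessing does not depend on $f$. Given any set of at most $f$ failed vertices and edges, the oracle estimates*

1. *the distance between two given vertices in time $f^2n^{o(1)}$;*
2. *all distances among $O(f)$ given vertices in time $f^\omega n^{o(1)}$.*

*Each query is answered correctly with high probability.*

To our knowledge, no earlier oracle combines stretch $1+\varepsilon$, polynomial space, and sublinear query time for superlogarithmic $f$, even for edge failures in unweighted graphs. Ours has sublinear query time up to $f=n^{1/2-\delta}$ for every constant $\delta>0$. The factor $n^{o(1)}$ in space and query time is $\exp(O(\sqrt{\log n\cdot\log(\varepsilon^{-1}\log n)}))$. For constant $f$, the polylogarithmic query times of [10, 16] therefore remain smaller.

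Each bound for single queries meets a barrier. Stretch below $3$ requires $\Omega(n^2)$ bits even without failures [32]. With stretch below $2$, the preprocessing followed by $n^2$ failure-free queries multiplies two Boolean matrices [15]. The query time is addressed in Theorem 4.

Our second result covers the range of subquadratic space.

**Theorem 2.** *For every integer $k\ge1$ and every $\varepsilon>0$ there is a constant $c$ with the following property. For every $f$, every undirected weighted graph has an $f$-DSO for vertex and edge failures with stretch $2k-1+\varepsilon$, space $O(f^cn^{1+1/k+\varepsilon})$, and query time $O(f^cn^\varepsilon)$. The preprocessing is randomized and takes time $O(n^c)$. With high probability, the guarantees hold for all queries simultaneously.*

Under the Erdős girth conjecture, this relation between stretch and space is optimal in $n$, up to the two terms $\varepsilon$, already without failures [32]. For example, stretch $3+\varepsilon$ now needs space $O(n^{3/2+\varepsilon})$ for every $f=n^{o(1)}$. The space bound of [3] approaches $n^2$ as $f$ grows. The constant $c$ is very large, however. If $f$ is a sizeable power of $n$ and a large stretch is acceptable, the oracles of [22, 29] are smaller.

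We then return to the $ST$-diameter $\operatorname{diam}(G,S,T)=\max_{s\in S,t\in T}d_G(s,t)$. An oracle for it receives a set $F$ of $f$ edges and estimates $\operatorname{diam}(G-F,S,T)$.

**Theorem 3.** *Let $G$ and $\varepsilon$ be as in Theorem 1, and let $S,T\subseteq V$ be non-empty. There is an $ST$-diameter oracle for any number $f$ of edge failures with stretch $3+\varepsilon$, space $n^{2+o(1)}$, expected preprocessing time $n^{\omega+o(1)}$, and query time $f^\omega n^{o(1)}$. For $S=T=V$ the stretch is $2+\varepsilon$. Each answer is correct with high probability.*

The second claim uses the reduction of [6]. The first needs a sharper reduction, since theirs gives $4+\varepsilon$. Two short arguments, in the style of [24, 25], show that the exponent $2$ in Theorem 1 and the constant $3$ in Theorem 3 are conditionally optimal.

**Theorem 4.** *Let $0<\delta<1$ be a constant, and consider oracles with polynomial preprocessing time.*

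1. *A DSO with stretch below $5/3$ and query time $f^{2-\delta}n^{o(1)}$ would refute the Online Matrix-Vector conjecture.*
2. *An $ST$-diameter oracle with stretch $3-\delta$ and query time $f^{O(1)}n^{1-\delta}$ would refute the Orthogonal Vectors conjecture, even if $|S|=1$.*

**Outline.** The rest of this section discusses earlier work, and Section 2 sets up notation. Sections 3 and 4 develop the structure behind both distance oracles. Sections 5 to 8 prove Theorems 1 to 4, in this order.

### 1.1 Related Work on Distance Sensitivity Oracles

The first $(1+\varepsilon)$-approximate oracle with fast queries for multiple edge failures is due to Chechik, Cohen, Fiat, and Kaplan [10]. Duan, Gu, and Ren [16] extended it to vertex failures. Both store decision trees whose size is exponential in $f$. The exact oracles of Duan and Ren [18] and of Dey and Gupta [14] take polynomial space, but their query time is super-exponential in $f$.

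The algebraic oracles of van den Brand and Saranurak [9] and of Karczmarz and Sankowski [28] are exact, polynomial in $f$, and work in directed graphs. They need small weights and time $\Omega(n)$ per failure set. For reachability alone, [9] achieves space $\widetilde O(n^2)$ and time $\widetilde O(f^\omega)$.

Chechik, Langberg, Peleg, and Roditty [11] gave a compact oracle with stretch $O(kf)$. Haeupler, Long, and Saranurak [23] obtained stretch $2^{\operatorname{poly}(k)}$, independent of $f$. Haeupler, Long, Roeyskoe, and Saranurak [22] reduced it to $O(k^4)$, and Long [29] reached $O(k^6)$ for vertex failures. The last three results rest on length-constrained expanders, which we do not use.

Small stretch in subquadratic space has been studied for unweighted graphs. Baswana and Khanna [2] essentially match the Thorup–Zwick bounds for one failure. For several edge failures, Bilò et al. obtain either sublinear query time with space $n^{2-O(1/f)}$ [3, 4], or stretch $2k-1$ in less space with superlinear query time [5].

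### 1.2 Related Work on Diameter Oracles

Henzinger, Lincoln, Neumann, and Vassilevska Williams [25] started the study of diameter oracles under failures. The strongest results for a single failure are by Hiken, Kirkpatrick, Nogler, and Vassilevska Williams [26]. For many failures, Bilò, Cohen, Friedrich, and Schirneck [7] achieve stretch $f+2$ in space $\widetilde O(fn)$. Further trade-offs follow by applying the reductions of [6] to the oracles above.

### 1.3 Techniques and Their Origins

Our main tool is a family of trees in which every vertex has total degree $n^{o(1)}$. *Every* path $Q$, shortest or not, can be traversed at cost $(1+\varepsilon)|Q|$ with $n^{o(1)}$ hops, each of which crosses a tree or an edge of $Q$ itself. The failures break the trees into few pieces, and we mark $fn^{o(1)}$ *terminals* on them. An attempt to shortcut a surviving path then either succeeds or runs into a broken tree, which leads to a terminal. It follows that some almost shortest surviving route visits a terminal every $n^{o(1)}$ hops. Routes with so few hops can be handled algebraically (Theorem 1) or stored explicitly (Theorem 2).

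Several ingredients are known.

- The levels of our construction follow the superclustering of Elkin and Peleg [20] and its use for hopsets [19, 27].
- Ashvinkumar, Bernstein, Deng, Gao, and Wein [1] construct hopsets in which each vertex lies on few shortcut paths. Their guarantee concerns the distances of the intact graph.
- Low-degree trees and their Euler tours were used against vertex failures by Duan and Pettie [17], and for distances in [16, 29].
- Rerouting a path through vertices next to the failures is the central idea of [10].
- Section 5.2 uses the method of Sankowski [31] and of [9]. Van den Brand, Forster, and Nazari [8] combined such algebra with emulators for dynamic graphs.
- Section 5.3 builds a hopset scale by scale, following Cohen [13]. Elkin and Trehan [21] do so under similarly restricted access to the graph.

## 2 Preliminaries

The graph $G=(V,E)$ is simple and undirected, with integer weights in $[1,W]$ for $W=\operatorname{poly}(n)$. A path may consist of a single vertex, and $|Q|$ denotes the weighted length of a path $Q$. The subpath from $x$ to $y$ is $Q[x,y]$. The diameter $\operatorname{diam}(Y)$ of a tree $Y$ is measured within $Y$.

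A failure set $F\subseteq V\cup E$ has size at most $f$, where $f\ge1$. We write $V(F)$ for the failed vertices together with the endpoints of the failed edges. Query vertices are assumed not to have failed. The notation $\widetilde O$ hides polylogarithmic factors in $n$. *With high probability* means with probability $1-n^{-C}$ for an arbitrarily large constant $C$. We assume $\varepsilon\le1$, prove bounds with $O(\varepsilon)$ in place of $\varepsilon$, and rescale at the end.

We use the standard greedy bound for hitting sets. Given at most $n$ subsets of an $N$-element universe, each of size at least $a$, one can find in near-linear time at most $(1+\ln n)N/a$ elements that hit them all.

The following result is needed only for the preprocessing time.

**Fact (Chuzhoy and Khanna [12]).** *Consider an undirected $n$-vertex graph with a fixed source and positive edge lengths of aspect ratio $R$. Under vertex deletions by an adaptive adversary, one can report $(1+\eta)$-approximate shortest paths from the source. Up to factors $\operatorname{poly}(1/\eta,\log R)$, the expected total update time is $n^{2+o(1)}$ and the expected time per path is $\widetilde O(n)$.*

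## 3 Shortcutting All Paths with Low-Degree Trees

A *scale* is a power of two $r$ with $1\le r\le2nW$. The *load* of a vertex $v$ in a family of trees is $\sum_{Y\ni v}(1+\deg_Y(v))$.

**Theorem 5.** *Let $K$ be an integer with $1\le K\le\log_2n$, and put $\beta=(\lceil40K/\varepsilon\rceil+6)^K$. For every scale $r$ there is a family $\mathcal Y_r$ of subtrees of $G$ such that the following hold.*

1. *Every tree in $\mathcal Y_r$ has diameter at most $2r$.*
2. *In all families together, every vertex has load at most $\Lambda=\widetilde O(n^{2/K})$.*
3. *The ends of every path $Q$ with $r/2<|Q|\le r$ are joined by at most $\beta$ hops of total cost at most $(1+\varepsilon)|Q|$. A hop either traverses an edge of $Q$ at the cost of its weight, or moves between two vertices of a tree $Y\in\mathcal Y_r$ at cost $\operatorname{diam}(Y)$.*

*The families can be computed in expected time $n^{2+o(1)}\operatorname{poly}(n^{1/K},1/\varepsilon)$.*

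### 3.1 A Hopset Lemma

We isolate the counting argument because it is used again in Section 5.3. A *shortcut* is a pair of vertices with a cost.

**Lemma 6.** *Let $q\ge2K$ be an integer, let $r>0$, and put $r_i=rq^{i-K}$. Consider a weighted graph with a set of shortcuts and vertex sets $U_0,\dots,U_K$, where $U_0$ contains all vertices and $U_K=\emptyset$. Assume the following for $0\le i<K$.*

> $(\ast)$ *If a path $Q$ with $|Q|\le r_{i+1}$ avoids $U_{i+1}$ and has both ends in $U_i$, then its ends are joined by at most three shortcuts of total cost at most $|Q|+10r_i$.*

*Then the ends of every path $Q$ with $|Q|\le r$ are joined by fewer than $(q+6)^K$ shortcuts and edges of $Q$, of total cost at most $|Q|+20Kr/q$.*

*Proof.* Let $\eta_i=5((1+2/q)^i-1)$. We show by induction that a path $Q$ that avoids $U_i$ and has $|Q|\le r_i$ needs fewer than $(q+6)^i$ hops, at cost at most $|Q|+\eta_ir_i$. For $i=0$ there is no such path.

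Let $Q$ avoid $U_{i+1}$ and have length at most $r_{i+1}=qr_i$. If $Q$ meets $U_i$, apply $(\ast)$ to the subpath between its first and last vertices in $U_i$. The vertices before and after this subpath form at most two paths that avoid $U_i$. If $Q$ does not meet $U_i$, it is itself such a path.

Cut these paths greedily into maximal pieces of length at most $r_i$, separated by single edges. Except for the last piece of each path, a piece together with the following edge is longer than $r_i$. So there are at most $q+2$ pieces, and at most $q+2$ edges join them to each other and to the middle subpath.

Apply the induction hypothesis to the pieces. The number of hops is at most $(q+2)(q+6)^i+3<(q+6)^{i+1}$. The additive error is at most $((q+2)\eta_i+10)r_i=\eta_{i+1}r_{i+1}$. This completes the induction. Finally, $\eta_K\le5(e^{2K/q}-1)\le20Kq^{-1}$. ∎

### 3.2 Hubs and Links

Fix a scale $r$. Let $q=\lceil40K/\varepsilon\rceil$, $r_i=rq^{i-K}$, and $\rho=\lceil4(1+\ln n)n^{1/K}\rceil$. A *hub* of level $i$ is a rooted subtree of $G$ of weighted depth at most $2r_i$. Hubs may overlap. The hubs of level $0$ are the $n$ single vertices. For $i=0,\dots,K-1$ we perform two steps.

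**First step: links.** We process the hubs of level $i$ one at a time and create paths called *links*. Let $Z$ be the set of vertices that lie on at least $\rho^2$ links of the current level. It starts empty and is updated after each hub.

A link of the hub $A$ is a path in $G-Z$ of length at most $r_{i+1}+r_i$. It leads from $A$ to another hub of level $i$, its *target*. The links of $A$ have distinct targets. We choose them so that one of two cases holds.

- $A$ has exactly $\rho$ links. We then call $A$ *full*.
- $A$ has fewer than $\rho$ links, and every hub $A'\ne A$ with $d_{G-Z}(A,A')\le r_{i+1}$ is the target of a link of length at most $d_{G-Z}(A,A')+r_i$.

Dijkstra's algorithm finds such links. The slack $r_i$ allows the faster method of Section 3.3.

**Second step: new hubs.** There are two kinds of hubs on level $i+1$.

For the first kind, greedily choose a set of level-$i$ hubs, the *centers*, that contains a target of every full hub. Attach each full hub that is not a center to one such center, together with the connecting link. Each center and its attachments form a connected subgraph. The shortest-path tree of this subgraph from the root of the center becomes a new hub. Its depth is at most $2r_i+(r_{i+1}+r_i)+4r_i\le2r_{i+1}$.

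For the second kind, greedily choose a set of links that covers the final set $Z$. Each chosen link, rooted at one end, becomes a new hub. Its depth is also at most $2r_{i+1}$.

Let $U_i$ be the set of vertices in hubs of level $i$. By construction, $U_{i+1}$ contains $Z$ and all full hubs of level $i$. The family $\mathcal Y_r$ consists of the hubs and links of all levels.

*Proof of Theorem 5, properties 1–3.* Let $N_i$ be the number of level-$i$ hubs, and suppose $N_i\le n$. Every full hub has $\rho$ targets, so there are at most $(1+\ln n)N_i/\rho$ centers. Every vertex of $Z$ lies on at least $\rho^2$ of the at most $\rho N_i$ links, so the same bound holds for the number of chosen links. Hence $N_{i+1}\le N_i/(2n^{1/K})$. It follows that $N_K=0$ and $U_K=\emptyset$.

Hubs thus have diameter at most $4r_{K-1}$, and links have length at most $r+r_{K-1}$. This gives property 1.

A vertex receives no further links of a level once it is in $Z$. It therefore lies on at most $\rho^2+\rho\le2\rho^2$ of them, for a load of at most $6\rho^2$. Each level-$i$ hub is used in at most one new hub, and each link in at most two. So the load from the hubs of level $i$ is at most $1+12i\rho^2$. Summing over levels and scales gives load $O(K^2\rho^2\log n)$, which is property 2.

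For property 3 we verify $(\ast)$, with moves inside trees as shortcuts. Let the ends of $Q$ lie in the level-$i$ hubs $A$ and $A'$. If $A=A'$, one hop of cost at most $4r_i$ suffices. Suppose $A\neq A'$. Since $Q$ avoids $U_{i+1}$, the hub $A$ is not full, and $Q$ avoids $Z$ at all times. Thus $A$ has a link to $A'$ of length at most $|Q|+r_i$. Crossing $A$, this link, and $A'$ costs at most $|Q|+9r_i$. Lemma 6 now gives an additive error of at most $20Kr/q\le\varepsilon r/2<\varepsilon|Q|$. ∎

### 3.3 Finding the Links Quickly

The second step takes time near-linear in the total size of the trees. It remains to implement the first.

Number the hubs of level $i$ from $1$ to $N_i$. Form a *group* for every residue class modulo each of the first $\lceil\rho\log_2n\rceil+1$ primes. There are $\widetilde O(\rho^2)$ groups. The difference of two hub numbers has at most $\log_2n$ prime factors. Hence, for any hub and any $\rho$ other hubs, some group contains the former and none of the latter.

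For each group, add a source to $G-Z$ and join it to all vertices of the group's hubs by edges of length $r_{i+1}$. Maintain the structure of [12] on this graph with $\eta=1/(2q)$. Suppose a vertex has distance $d\le r_{i+1}$ from the group. The reported path, without its first edge, then has length at most $d+\eta(d+r_{i+1})\le d+r_i$.

To process $A$, query every structure with every vertex of $A$ outside $Z$. Remove any cycles and the first edge from each answer, and attribute it to a hub of the group that contains its new first vertex. Discard the path if this hub is $A$ or its length exceeds $r_{i+1}+r_i$. For each hub found, keep the shortest of its paths. If at least $\rho$ hubs are found, any $\rho$ of the kept paths serve as links.

Otherwise we use all kept paths. Consider a hub $A'\ne A$ at distance $d\le r_{i+1}$ from $A$. Some group contains $A'$, but neither $A$ nor any other hub that was found. For the vertex of $A$ closest to $A'$, this group returns a path of length at most $d+r_i$. The path is not discarded, so it is attributed to a found hub of the group. This hub can only be $A'$, as required.

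There are $\widetilde O(\rho^2)$ structures per level and scale, and $\widetilde O(\rho^2n\Lambda)$ path queries in total. This completes the proof of Theorem 5. ∎

## 4 Routes under Failures

### 4.1 Blocks and Terminals

Fix an Euler tour of every tree $Y$. A vertex $v$ occurs in it at most $1+\deg_Y(v)$ times. Build a balanced binary tree over the positions of the tour. Each of its nodes defines a contiguous subwalk, which we call a *block* of $Y$. The root block is the entire tour, and the leaf blocks are single vertices. Every block of $Y$ has *cost* $\operatorname{diam}(Y)$. There are $O(n\Lambda)$ blocks, and each vertex lies in at most $\Lambda'=O(\Lambda\log n)$ of them.

A tree or block is *damaged* if it contains an element of $F$, and *intact* otherwise. An intact block spans a subtree of $Y$. Its cost therefore bounds the distance in $G-F$ between any two of its vertices.

The set $X_F$ of *terminals* consists of $V(F)\setminus F$ and the first vertex of every intact block whose parent is damaged. At most $f\Lambda'$ blocks are damaged, so $|X_F|=O(f\Lambda')$. We store the tour positions of every vertex, which lets us list the damaged blocks and $X_F$ in time $\widetilde O(f\Lambda')$. The terminals have the following property.

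> $(\ast\ast)$ If a vertex $x\notin F$ lies in a damaged tree $Y$, then some intact block of $Y$ contains both $x$ and a terminal.

Indeed, start at a leaf block of $x$ and move up to its last intact ancestor.

A *route* is a sequence of vertices in which each consecutive pair, a *hop*, is labeled with an edge, a tree, or a block containing both vertices. Its cost is the sum of the weights, diameters, and costs of the labels, respectively. A route is *intact* if none of its vertices or labels is failed or damaged. An intact route from $x$ to $y$ costs at least $d_{G-F}(x,y)$.

Theorem 2 needs a stronger notion. Let $\Gamma_r$ be the unweighted graph on $V$ in which two vertices are adjacent if some tree of $\mathcal Y_r$ contains both. For $Y\in\mathcal Y_r$ and an integer $\tau\ge1$, let $N_\tau(Y)$ be the set of vertices at $\Gamma_r$-distance less than $\tau$ from $V(Y)$. The tree $Y$ is *$\tau$-safe* if $N_\tau(Y)\cap V(F)=\emptyset$. Such a tree is intact.

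A route is *$\tau$-safe* if it is intact and all its tree labels are $\tau$-safe. Block labels, including root blocks, only have to be intact. For Theorem 1 the case $\tau=1$ suffices.

### 4.2 Decomposing a Replacement Path

**Lemma 7.** *Let $Q$ be a path from $x$ to $y$ in $G-F$. At least one of the following exists.*

- *(a) A $\tau$-safe route from $x$ to $y$ with at most $\beta$ hops, no block hop, and cost at most $(1+\varepsilon)|Q|$.*
- *(b) A $\tau$-safe route from $x$ to $X_F$ with at most $\beta+\tau$ hops, at most $\tau$ block hops, and cost at most $6\tau|Q|$.*

*Proof.* If $x=y$, the route without hops satisfies (a). Otherwise choose the scale $r$ with $r/2<|Q|\le r$, and take the route of Theorem 5. Its edge hops belong to $Q$ and thus avoid $F$. If all its trees are $\tau$-safe, we have (a).

If not, stop just before the first tree $Y_1$ that is not $\tau$-safe. We are then at a vertex $z_0\notin F$ of $Y_1$. For some $j\le\tau$ there are trees $Y_2,\dots,Y_j\in\mathcal Y_r$ and vertices $z_1,\dots,z_j$ with $z_{i-1},z_i\in V(Y_i)$ and $z_j\in V(F)$.

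Move from $z_{i-1}$ to $z_i$ through the root block of $Y_i$ as long as $Y_i$ is intact. At the first damaged tree, use $(\ast\ast)$ to move to a terminal. If no tree is damaged, we arrive at $z_j\in V(F)\setminus F$, which is a terminal. The cost is at most $2|Q|+2r\tau\le6\tau|Q|$. ∎

The next lemma is the basis of both oracles. Its hop bound does not depend on $f$.

**Lemma 8.** *Let $X_F\subseteq X\subseteq V\setminus F$, and let $s,t\in X$ be connected in $G-F$. Then $s$ and $t$ are joined by a sequence of $\tau$-safe routes of total cost at most $(1+2\varepsilon)d_{G-F}(s,t)$. Each of these routes has both ends in $X$, at most $h=O(\tau\beta/\varepsilon)$ hops, and at most $2\tau$ block hops.*

*Proof.* Let $P$ be a shortest $s$-$t$-path in $G-F$, and put $x_0=s$. While $x_j\ne t$, let $x_{j+1}$ be the first vertex $y$ after $x_j$ such that no route of type (a) exists for $P[x_j,y]$. If there is no such vertex, let $x_{j+1}=t$. Put $\ell_j=|P[x_j,x_{j+1}]|$. For each $j$ we obtain two $\tau$-safe routes.

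The *step* from $x_j$ to $x_{j+1}$ consists of a route of type (a) to the predecessor of $x_{j+1}$ on $P$, followed by one edge of $P$. It has at most $\beta+1$ hops, no block hop, and cost at most $(1+\varepsilon)\ell_j$.

The *exit* from $x_j$ leads to $X$. It has at most $\beta+\tau$ hops, at most $\tau$ block hops, and cost at most $6\tau\ell_j$. If (a) fails for $P[x_j,x_{j+1}]$, then (b) provides the exit. Otherwise $x_{j+1}=t\in X$, and the route of type (a) is an exit.

Let $a=\lceil12\tau/\varepsilon\rceil$. The lengths $\ell_j$ sum to $|P|$. So for some residue class modulo $a$, the $\ell_j$ with $j$ in this class sum to at most $|P|/a$. Concatenate all steps. At each $x_j$ of the chosen class, insert a round trip along its exit. The round trips cost at most $12\tau|P|/a\le\varepsilon|P|$ in total.

Cut the resulting route at the turning points of the round trips. Every part consists of at most $a$ steps and at most two exits. The claim follows with $h=a(\beta+1)+2(\beta+\tau)$. ∎

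## 5 Near-Exact Distance Oracles

We prove Theorem 1. Set $\tau=1$ and

$$K=\left\lceil\sqrt{\frac{\log n}{\log(\varepsilon^{-1}\log n)}}\,\right\rceil .$$

Then $n^{1/K}$ and $(\varepsilon^{-1}K\log n)^{O(K)}$ are both at most $\exp(O(\sqrt{\log n\cdot\log(\varepsilon^{-1}\log n)}))=n^{o(1)}$. The same holds for $\beta$, $h$, and $\Lambda'$. Given a query, let $X$ consist of $X_F$ and the query vertices. Thus $|X|=fn^{o(1)}$.

### 5.1 The Terminal Graph

Form a graph $H$ by adding to $G$ one node for every block. Join this node to the vertices of the block by edges whose weight is half the cost of the block. The graph $H$ has $n^{1+o(1)}$ nodes.

Let $H_F$ arise from $H$ by removing $F$ and the damaged blocks. Distances in $H_F$ between vertices of $V\setminus F$ equal those in $G-F$. An intact route with at most $h$ hops gives a walk in $H_F$ of the same cost with at most $2h$ edges.

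For each power of two $D$ with $1\le D\le8nW$, put $\mu_D=\varepsilon D/(2h)$. Give each edge $e$ of $H$ the positive integer weight $w_D(e)=\lfloor w(e)/\mu_D\rfloor+1$. Let $d_D$ denote distance in $H_F$ under $w_D$, and let $L=\lceil2h/\varepsilon\rceil+2h$. The *terminal graph* $J$ is the undirected graph on $X$ with weights

$$w_J(x,y)=\min\{\mu_D\,d_D(x,y) : D\text{ with }d_D(x,y)\le L\}.$$

The edge is absent if no $D$ qualifies.

**Lemma 9.** *For all $x,y\in X$ we have $d_{G-F}(x,y)\le d_J(x,y)\le(1+2\varepsilon)^2d_{G-F}(x,y)$.*

*Proof.* Weights are only rounded up, which gives the first inequality. For the second, consider one of the routes of Lemma 8, with distinct ends $u,v$ and cost $\ell$. We have $1\le\ell\le3nW$. Choose $D$ with $D/2<\ell\le D$. Then $d_D(u,v)\le\ell/\mu_D+2h\le L$. Hence $w_J(u,v)\le\ell+\varepsilon D\le(1+2\varepsilon)\ell$. Summing over the routes proves the claim. ∎

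### 5.2 Data Structure for the Terminal Graph

A *probe* with a set $U\subseteq X$ returns $\min_{y\in U}w_J(x,y)$ for all $x\in X\setminus U$.

**Lemma 10.** *In time $n^{\omega+o(1)}$ one can preprocess $H$ into a data structure of size $n^{2+o(1)}$ with the following properties. Given $F$ and $X$, it performs a probe in time $f^2n^{o(1)}$, and it computes all of $J$ in time $f^\omega n^{o(1)}$. Each result is correct with high probability.*

*Proof.* Treat each $D$ separately. Let $\mathbb F$ be a prime field of sufficiently large polynomial size. We compute in the ring $\mathbb F[z]/(z^{L+1})$, where an operation takes time $n^{o(1)}$.

For each of the two orientations $(u,v)$ of an edge of $H$, choose an independent random $a_{uv}\in\mathbb F$ and put $\mathbf A_{uv}=a_{uv}z^{w_D(u,v)}$. All other entries of $\mathbf A$ are zero. Every entry is divisible by $z$, so

$$\mathbf M=(\mathbf I-\mathbf A)^{-1}=\sum_{j=0}^{L}\mathbf A^j=\prod_{j=0}^{\lfloor\log_2L\rfloor}\bigl(\mathbf I+\mathbf A^{2^j}\bigr).$$

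We compute $\mathbf M$ with $O(\log L)$ matrix products and store it.

Given $F$, obtain $\mathbf A_F$ from $\mathbf A$ by zeroing the rows of the removed nodes and the entries of the failed edges. Let $\mathbf M_F=(\mathbf I-\mathbf A_F)^{-1}$. For $x\in X$, the coefficient of $z^\ell$ in $\sum_{y\in U}\mathbf M_F[x,y]$ is a sum of monomials in the $a_{uv}$. There is one monomial for each walk in $H_F$ from $x$ to $U$ of $w_D$-length $\ell$.

This coefficient vanishes for $\ell<d_D(x,U)$. For $\ell=d_D(x,U)\le L$, the walks are simple paths and have distinct monomials. The coefficient is then a non-zero polynomial of degree at most $L$. By the Schwartz–Zippel lemma it evaluates to zero with probability at most $L/|\mathbb F|$. So a probe reduces to multiplying the submatrix $\mathbf M_F[X,X]$ by the indicator vector of $U$, and the submatrix itself reveals $J$.

Write $\mathbf A-\mathbf A_F=\mathbf B\mathbf C$ as follows.

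- For each removed node $u$, the matrix $\mathbf B$ has the column $e_u$ and $\mathbf C$ has the row $e_u^{\mathsf T}\mathbf A$.
- For each orientation $(u,v)$ of a failed edge with $u\notin F$, the matrix $\mathbf B$ has the column $e_u$ and $\mathbf C$ has the row $\mathbf A_{uv}e_v^{\mathsf T}$.

The inner dimension is $O(f\Lambda')$. The Woodbury identity gives

$$\mathbf M_F=\mathbf M-\mathbf M\mathbf B\,(\mathbf I+\mathbf C\mathbf M\mathbf B)^{-1}\,\mathbf C\mathbf M .$$

The columns of $\mathbf M\mathbf B$ are columns of $\mathbf M$. The rows of $\mathbf C\mathbf M$ have the form $e_u^{\mathsf T}(\mathbf M-\mathbf I)$ or $\mathbf A_{uv}e_v^{\mathsf T}\mathbf M$. Hence every entry of $\mathbf M\mathbf B$, $\mathbf C\mathbf M$, and $\mathbf C\mathbf M\mathbf B$ is available in $O(1)$ ring operations.

Since $\mathbf C$ is divisible by $z$, the inverse in the middle exists and equals $\sum_{j=0}^L(-\mathbf C\mathbf M\mathbf B)^j$. Multiplying $\mathbf M_F[X,X]$ by a vector therefore takes $O(L)$ matrix-vector products of dimension $fn^{o(1)}$. Computing the whole submatrix takes $O(\log L)$ matrix products of that dimension. ∎

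Part 2 of Theorem 1 follows. We compute $J$ and run Zwick's algorithm [34], which finds $(1+\varepsilon)$-approximate distances between all pairs in time $|X|^{\omega}n^{o(1)}$.

### 5.3 Query Algorithm

For part 1 we do not compute $J$ explicitly. A shortest path in $J$ may have many edges, so we first build a hopset for $J$ through probes.

**Lemma 11.** *Let $J$ be an undirected graph on a set $X$ of at most $n$ vertices, with weights in $[1,\operatorname{poly}(n)]$. With high probability, $(1+\varepsilon)$-approximate distances from a vertex $s$ can be computed with $n^{o(1)}$ probes and $|X|n^{o(1)}$ additional time.*

*Proof.* Choose an integer $1\le\lambda=O(\log n)$ such that all finite distances are at most $2^\lambda$. Put $\gamma=\varepsilon/(2\lambda)$, $q=\lceil80K/\gamma\rceil$, and $b=(q+6)^K=n^{o(1)}$. We maintain an explicit set $E'$ of additional edges, none shorter than the $J$-distance of its ends. After $j$ phases, the following invariant holds.

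> Any $x,y$ with $d_J(x,y)\le2^j$ are joined in $J+E'$ by a walk with at most $b$ edges and length at most $(1+2\gamma j)d_J(x,y)$.

For $j=0$ it holds with $E'=\emptyset$. We describe the next phase for $j<\lambda$.

*Searches.* Let $J'$ arise from $J+E'$ by rounding all weights up to multiples of $\nu=\gamma2^j/(2b+1)$. Put $r=2^{j+2}$. Suppose $2^j\le d_J(x,y)\le2^{j+1}$. A shortest $x$-$y$-path splits into two subpaths of length at most $2^j$ and one edge between them. The invariant gives a walk with at most $2b+1$ edges, so

$$d_{J'}(x,y)\le(1+2\gamma j+\gamma)\,d_J(x,y)\le r.\tag{1}$$

A *search* from a set $U$ computes all values $d_{J'}(U,x)$ that are at most $2r$. It runs Dijkstra's algorithm and settles all vertices of equal distance together. Their edges in $J$ are relaxed by a single probe, since rounding commutes with taking minima. Their edges in $E'$ are relaxed explicitly. A search uses at most $2r/\nu+1=n^{o(1)}$ probes.

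By (1), a search from $s$ gives the required estimates for the vertices at distance between $2^j$ and $2^{j+1}$. No search underestimates a distance in $J$, so we output the minimum over all phases.

*New shortcuts.* All distances now refer to $J'$. Put $r_i=rq^{i-K}$. For $0\le i<K$, let $V_i$ contain each vertex independently with probability $n^{-i/K}$, and let $V_K=\emptyset$. Let $U_i$ be the set of vertices within distance $2r_i$ of $V_i$. For every $i<K$ we want two kinds of shortcuts, each weighted by the distance of its ends:

1. from every $y\in U_i$ to some nearest vertex of $V_i$;
2. from every $x\notin U_{i+1}$ to all vertices of $V_i$ within distance $2r_{i+1}$.

They satisfy $(\ast)$. Indeed, let $Q$ lead from $x$ to $y$, and let $v\in V_i$ be the vertex chosen for $y$. Then $d_{J'}(x,v)\le|Q|+2r_i\le2r_{i+1}$. So the shortcuts $xv$ and $vy$ exist and cost at most $|Q|+4r_i$. The additive error in Lemma 6 is $20Kr/q\le\gamma2^j$. Together with (1), this shows that adding the shortcuts to $E'$ establishes the invariant for $j+1$.

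*Finding the shortcuts.* With high probability, every vertex needs at most $g=O(n^{1/K}\log n)$ shortcuts of the second kind for each $i$. To see this, fix a large constant $C$. A ball with more than $Cn^{(i+1)/K}\log n$ vertices meets $V_{i+1}$, and no such ball exists for $i=K-1$. A smaller ball contains $O(n^{1/K}\log n)$ vertices of $V_i$ by Chernoff's bound.

Given a set $U$, run a search for every bit position and bit value, starting from the vertices of $U$ whose identifiers have this value in this position. Consider a vertex $x$ within distance $2r$ of $U$. Its nearest vertex in $U$ is unique exactly if, in every position, only one of the two values attains the minimum distance. These values then spell its identifier, and we record the shortcut from $x$ to it.

For every $i$ and every rate $2^{-a}$ with $0\le a\le\lceil\log_2n\rceil+1$, do this for $O(g\log n)$ random subsets $U\subseteq V_i$ sampled at that rate. At a suitable rate, a given shortcut of the second kind is recorded with probability $\Omega(1/g)$. It suffices that its end in $V_i$ is sampled and the other vertices of $V_i$ in the ball are not. For the first kind, some rate samples exactly one of the tied nearest vertices with constant probability.

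So all required shortcuts are recorded with high probability. At the end of the phase we add all recorded shortcuts to $E'$. In total there are $n^{o(1)}$ searches, and $|E'|\le|X|n^{o(1)}$. ∎

*Proof of Theorem 1.* The preprocessing consists of Theorem 5 and Lemma 10. Part 2 was shown above. For part 1, we run Lemma 11 with the probes of Lemma 10. This takes time $f^2n^{o(1)}$, and by Lemma 9 the stretch is $1+O(\varepsilon)$.

The probes are chosen adaptively, so the error probability needs an argument. Fix the coins of the query algorithm and consider the run in which all probes are answered correctly. Its probe sets do not depend on the values $a_{uv}$. By a union bound, the data structure answers all of them correctly with high probability. The actual run then coincides with this one. ∎

## 6 Compact Distance Oracles

We prove Theorem 2. Here $k$ and $\varepsilon$ are constants. Set $\tau=3^k$ and $K=\lceil32k\tau/\varepsilon\rceil$, and assume $n\ge2^K$. Then $\beta$ and the hop bound $h$ of Lemma 8 are constants.

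Every block hop will cost a factor $\Lambda'=\widetilde O(n^{2/K})$ in space, while a safe tree hop will cost only a factor $\widetilde O(f)$. It is therefore essential that the number of block hops in Lemma 8 does not depend on $K$.

### 6.1 Representative Routes

The next lemma is a variant of the sunflower argument for representative families, a technique that goes back to Monien [30]. A single failure may damage many trees, so we identify a tree by the vertices near it.

**Lemma 12.** *Let $\mathcal R$ be a set of routes with a common start, each with at most $kh$ hops and at most $2k\tau$ block hops. Let $\theta,g\ge1$ be integers. In time $n^{O(kh)}$ one can compute $\mathcal S\subseteq\mathcal R$ with the following properties, where $\Phi=\widetilde O(f^{2kh+1}\Lambda'^{\,2k\tau})$.*

1. *$|\mathcal S|\le g\Phi$, and at most $\Phi$ routes of $\mathcal S$ end in any one vertex.*
2. *Let $|F|\le f$ and let $R\in\mathcal R$ be $3\theta$-safe. Then some $\theta$-safe route of $\mathcal S$ has the same end as $R$, or the $\theta$-safe routes of $\mathcal S$ have more than $g$ distinct ends.*

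*Proof.* The *pattern* of a route records its number of hops and, for each hop, whether the label is an edge, a block, or a tree, and in the last case its scale. There are $\widetilde O(1)$ patterns. We treat each separately and take the union of the results.

View a route as a tuple of $\ell\le2kh+1$ vertices and labels, in positions $1,\dots,\ell$. Add a position $0$ that repeats the end vertex. We assign *tags* to the entries. A tree $Y$ has the tags $N_\theta(Y)$. Any other entry has itself as its only tag.

Given $F$, we define *bad* tags for the positions $p\ge1$. In vertex, edge, and block positions, these are the failed vertices, failed edges, and damaged blocks, respectively. In tree positions they are the vertices of $V(F)$. A route is $\theta$-safe exactly if it has no bad tag in positions $1,\dots,\ell$. Position $p$ has at most $b_p$ bad tags, where $b_p=f\Lambda'$ for block positions and $b_p=2f$ otherwise. Put $b_0=g$.

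A *constraint* consists of a set $I\subseteq\{0,\dots,\ell\}$ and one tag for each position in $I$. A route *matches* the constraint if it has these tags in these positions. Define

$$\operatorname{cap}(I)=\prod_{p\notin I}\bigl((\ell+2)\,b_p\bigr).$$

Greedily choose an inclusion-maximal $\mathcal S$ such that every constraint is matched by at most $\operatorname{cap}(I)$ of its routes. There are $n^{O(kh)}$ routes and constraints, which bounds the time. The sets $I=\emptyset$ and $I=\{0\}$ give property 1.

Suppose property 2 fails for $F$ and $R$. Then the $\theta$-safe routes of $\mathcal S$ have at most $g$ ends, and the end of $R$ is not among them. Declare these ends to be the bad tags of position $0$. Now every route of $\mathcal S$ has a bad tag, while $R$ has none. Hence $R\notin\mathcal S$. By maximality, $R$ matches some constraint, with position set $I$, that is matched by exactly $\operatorname{cap}(I)$ routes of $\mathcal S$.

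None of these routes has a bad tag in a position of $I$. Outside the tree positions this holds because the entry equals that of $R$. In a tree position, the entry $Y'$ shares a tag with the tree $Y$ of $R$. Every vertex of $N_\theta(Y')$ then has $\Gamma_r$-distance at most $3(\theta-1)+1<3\theta$ from $V(Y)$. Since $Y$ is $3\theta$-safe, no such vertex is in $V(F)$.

So each of these routes has a bad tag in some position $p\notin I$. Extending the constraint by this tag shows that their number is at most

$$\sum_{p\notin I}b_p\operatorname{cap}(I\cup\{p\})\le\frac{\ell+1}{\ell+2}\operatorname{cap}(I).$$

This is a contradiction. ∎

### 6.2 Data Structure

We adapt the sampling scheme of Thorup and Zwick [32]. Let $V_0=V$. For $1\le i<k$, keep each vertex of $V_{i-1}$ in $V_i$ independently with probability $n^{-1/k}$. Let $V_k=\emptyset$.

Let $D$ range over the powers of $1+\varepsilon$ in $[1,6nW]$. A route has *order $i$* with respect to $D$ if it has at most $ih$ hops, at most $2i\tau$ block hops, and cost at most $iD$.

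For every vertex $u$, every $0\le i<k$, and every $D$, apply Lemma 12 to all routes of order $i+1$ from $u$ to $V_i$. Use $\theta=3^{k-i-1}$ and $g=\lceil Cfn^{1/k}\log n\rceil$ for a large constant $C$. Call the result $\mathcal S(u,i,D)$, and store its routes in a search tree keyed by their ends.

We also store a list of the *pivot routes* of $u$. These are the route without hops and, for all $i$ and $D$, the routes of $\mathcal S(u,i,D)$ that end in $V_{i+1}$. Including the Euler tours, the total space is $\widetilde O(ng\Phi)$.

The set $\mathcal S(u,i,D)$ is determined before $V_{i+1}$ is sampled, and there are $n^{O(f)}$ failure sets. Chernoff and union bounds therefore give the following with high probability.

- $|V_{k-1}|\le g$.
- For all $u$, $D$, $F$, and $i\le k-2$: if the $3^{k-i-1}$-safe routes of $\mathcal S(u,i,D)$ have more than $g$ ends, then one of these ends is in $V_{i+1}$.
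- Each set $\mathcal S(u,i,D)$ has $O(g\Phi n^{-1/k})$ ends in $V_{i+1}$. Hence each vertex has $\widetilde O(f\Phi^2)$ pivot routes.

### 6.3 Query Algorithm

For $u,v\notin F$, consider all pairs of intact routes with a common end, where one is a pivot route of $u$ or $v$ and the other is a stored route of the other vertex. Let $\hat d(u,v)$ be the least total cost of such a pair. Then $\hat d(u,v)\ge d_{G-F}(u,v)$. Once the damaged blocks are listed, $\hat d(u,v)$ can be computed in time $\widetilde O(f\Phi^3)$. The algorithm tests only whether routes are intact. Safety is needed only in the analysis.

**Lemma 13.** *If $u$ and $v$ are joined by a $3^k$-safe route $R$ of order $1$ with respect to $D$, then $\hat d(u,v)\le(2k-1)D$.*

*Proof.* Suppose that for some $i<k$ one of the two vertices, say $u$, has a $3^{k-i}$-safe pivot route of order $i$ ending in some $w\in V_i$. For $i=0$, the route without hops is one. Prepending $R$ gives a $3^{k-i}$-safe route of order $i+1$ from $v$ to $w$.

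Apply property 2 of Lemma 12 to $\mathcal S(v,i,D)$. In the first case, this set has an intact route to $w$, and $\hat d(u,v)\le iD+(i+1)D\le(2k-1)D$.

In the second case, its $3^{k-i-1}$-safe routes have more than $g$ ends in $V_i$. This forces $i\le k-2$, and one of the ends lies in $V_{i+1}$. So $v$ has a $3^{k-i-1}$-safe pivot route of order $i+1$ to $V_{i+1}$, and we repeat the argument with $i+1$. The first case occurs at the latest for $i=k-1$. ∎

*Proof of Theorem 2.* Given $(s,t,F)$, put $X=X_F\cup\{s,t\}$. Return the $s$-$t$-distance in the complete graph on $X$ with weights $\hat d$. This value is at least $d_{G-F}(s,t)$.

Each route of Lemma 8 with distinct ends has order $1$ for some $D$ that exceeds its cost by a factor of at most $1+\varepsilon$. By Lemma 13, the stretch is at most $(2k-1)(1+\varepsilon)(1+2\varepsilon)$.

The query time is $\widetilde O((f\Lambda')^2f\Phi^3)=\widetilde O(f^{O(kh)}\Lambda'^{\,8k\tau})$. By the choice of $K$ we have $\Lambda'^{\,8k\tau}=\widetilde O(n^{\varepsilon/2})$. The same estimate bounds the space $\widetilde O(ng\Phi)$ by $O(f^{O(kh)}n^{1+1/k+\varepsilon})$. With the links found by Dijkstra's algorithm, the preprocessing takes time $n^{O(kh)}$. ∎

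## 7 *ST*-Diameter Oracles

As in [6], we add to the original $ST$-diameter the largest replacement distance between certain endpoints of failed edges. The reduction of [6] selects the two endpoints separately. We save one unit of stretch by imposing a joint condition on the pair.

*Proof of Theorem 3.* We build three oracles with Theorem 1. The first is for $G$. For the second, multiply all weights by $\lceil1/\varepsilon\rceil$ and join a new vertex to $S$ by edges of weight $1$. Distances from this vertex approximate $d_{G-F}(u,S)$ for all $u\notin S$. For $u\in S$ this distance is $0$. The third oracle does the same for $T$. Write $\hat d$ for all these estimates, and let $\sigma=1+O(\varepsilon)$ bound their stretch.

Put $D_0=\operatorname{diam}(G,S,T)$ and $D^*=\operatorname{diam}(G-F,S,T)\ge D_0$. During preprocessing, $n^2$ failure-free queries give a value $\widehat D_0$ with $D_0\le\widehat D_0\le\sigma D_0$. If it is infinite, we always answer $\infty$. Otherwise, call a pair $(u,v)\in V(F)^2$ *relevant* if

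$$\hat d(u,S)+\hat d(v,T)\le\sigma\widehat D_0 .$$

The oracle returns $\widehat D=\widehat D_0+\max\hat d(u,v)$. The maximum ranges over the relevant pairs and is $0$ if there are none. By part 2 of Theorem 1, this takes time $f^\omega n^{o(1)}$.

We first show $D^*\le\widehat D$. Take $s\in S$, $t\in T$, and a shortest $s$-$t$-path in $G$. If the path survives, then $d_{G-F}(s,t)\le D_0$. Otherwise, let $u$ and $v$ be its first and last vertices in $V(F)$. The parts before $u$ and after $v$ survive, so $d_{G-F}(s,u)+d_{G-F}(v,t)\le D_0$. Hence $(u,v)$ is relevant, and $d_{G-F}(s,t)\le D_0+d_{G-F}(u,v)\le\widehat D$.

Conversely, every relevant pair satisfies

$$d_{G-F}(u,v)\le d_{G-F}(u,S)+D^*+d_{G-F}(v,T)\le D^*+\sigma^2D_0 .$$

Therefore $\widehat D\le\sigma D_0+\sigma(D^*+\sigma^2D_0)\le3\sigma^3D^*$. If $S=T=V$, then $d_{G-F}(u,v)\le D^*$ holds directly, and $\widehat D\le2\sigma D^*$. ∎

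## 8 Lower Bounds

We use the two conjectures in the following forms.

- The *Online Matrix-Vector conjecture* implies that, after polynomial preprocessing of a Boolean $N\times N$ matrix $\mathbf A$, one cannot evaluate $N$ Boolean products $u^{\mathsf T}\mathbf Av$, given online, in total time $N^{3-\Omega(1)}$ [24].
- The *Orthogonal Vectors conjecture* concerns two sets $A,B\subseteq\{0,1\}^d$ of size $N$. It states that one cannot decide in time $N^{2-\Omega(1)}\operatorname{poly}(d)$ whether some $a\in A$ and $b\in B$ are orthogonal [33].

Both are understood to cover randomized algorithms.

*Proof of Theorem 4.* For part 1, take the bipartite graph of $\mathbf A$. Join a vertex $s$ to all rows and a vertex $t$ to all columns, with unit weights throughout. Given $u$ and $v$, fail the edges from $s$ to the rows with $u_i=0$ and from $t$ to the columns with $v_j=0$. These are at most $2N$ failures. The $s$-$t$-distance is then $3$ if $u^{\mathsf T}\mathbf Av=1$, and at least $5$ otherwise. The assumed oracle would evaluate $N$ products in time $N^{3-\delta+o(1)}$.

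For part 2, let the preprocessing time be $O(n^c)$ with $c\ge1$, and put $\alpha=1/(2c)$. Split $A$ into $O(N^{1-\alpha})$ groups of size at most $N^\alpha$. For each group, build a graph with a source $s$, coordinate vertices $x_1,\dots,x_d$, and a target $t_a$ for each vector $a$ in the group. Join $s$ to every $x_i$ with weight $1$. Join $x_i$ to $t_a$ with weight $M=\lceil2/\delta\rceil$ whenever $a_i=1$. Let $S=\{s\}$, and let $T$ be the set of targets.

For $b\in B$, fail the edges $\{s,x_i\}$ with $b_i=0$. If $a$ is not orthogonal to $b$, then $t_a$ has distance $M+1$ from $s$. If it is orthogonal, every path from $s$ to $t_a$ passes through another target, so the distance is at least $3M+1>(3-\delta)(M+1)$. One query with at most $d$ failures thus decides whether the group contains a vector orthogonal to $b$.

Preprocessing all groups takes time $N^{3/2}\operatorname{poly}(d)$. All queries together take time $N\cdot N^{1-\alpha}\cdot N^{\alpha(1-\delta)}\operatorname{poly}(d)=N^{2-\alpha\delta}\operatorname{poly}(d)$. ∎
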